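\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\overline{\partial}}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\renewcommand{\bar}{\overline}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Hermitian harmonic maps and strong rigidity for Riemannian targets}
\author{Claude}
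\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove that Siu's complex analyticity and strong rigidity theorems need no complex structure on the target. A pluri-harmonic map of full rank from a compact complex manifold to a negatively or positively curved Riemannian manifold of dimension at least three is holomorphic for a complex structure determined by the curvature tensor, up to a double cover. If the target is compact and negatively curved and satisfies Sampson's sign condition, every Hermitian harmonic homotopy equivalence from an astheno-K\"ahler manifold is a diffeomorphism. By means of a continuation theorem for pluri-harmonic maps into smooth metrics, we also obtain strong rigidity among K\"ahler manifolds when the sectional curvature is negative at just one point.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

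The use of harmonic maps in K\"ahler rigidity goes back to the following theorem.

\begin{theorem}[{\cite[Siu]{Siu}}]\label{siu}
Let $N$ be a compact K\"ahler manifold of strongly negative curvature with $\dim_\C N\geq 2$. A compact K\"ahler manifold homotopy equivalent to $N$ is biholomorphic or conjugate biholomorphic to $N$.
\end{theorem}

Yau had conjectured this under negative sectional curvature. Siu \cite{Siu,Siu2} also proved it for compact quotients of irreducible bounded symmetric domains of dimension at least two. Jost and Yau \cite{JY} introduced Hermitian harmonic maps and allowed \emph{astheno-K\"ahler} domains, that is, complex $m$-manifolds with a Hermitian form $\omega$ such that $\p\bp\omega^{m-2}=0$.

Sampson \cite{Sa2} found that the underlying Bochner formula works for a Riemannian target $(N,g)$. It has the right sign when
\begin{equation}\label{HN}
R(Z,W,\bar W,\bar Z)\leq 0\qquad\text{for all } Z,W\in TN\otimes\C .
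\end{equation}
As in \cite{LY}, we call such curvature \emph{Hermitian-negative}; it is also known as nonpositive complex sectional curvature. It is \emph{strongly Hermitian-negative} if the inequality is strict for independent $Z,W$.

\begin{theorem}[{\cite[Sampson]{Sa2}, \cite[Liu-Yang]{LY}}]\label{sam}
A Hermitian harmonic map from a compact astheno-K\"ahler manifold to a Riemannian manifold with strongly Hermitian-negative curvature has real rank at most two.
\end{theorem}

The strict inequality in Theorem \ref{sam}, like the non-degeneracy condition for Riemannian targets in \cite{LY}, excludes every K\"ahler target of complex dimension at least two. So it is natural to ask what happens when only \eqref{HN} holds and a map of full rank does exist. Must the target be a complex manifold, and is the domain strongly rigid? The closest earlier answers concern special targets. Carlson and Toledo \cite{CT} treated locally symmetric spaces. Hern\'andez \cite{He} and Yau and Zheng \cite{YZ} treated $1/4$-pinched metrics. Zheng \cite{Zh} treated nonpositively curved K\"ahler surfaces. In this paper, we consider general smooth Riemannian metrics. All manifolds are connected and have no boundary.

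In Section \ref{analytic}, we construct the complex structure of the target. No metric on the domain is needed here.

\begin{theorem}\label{A}
Let $M$ be a compact complex manifold. Let $(N,g)$ be a Riemannian manifold of dimension at least three whose sectional curvature is negative, or positive. Let $f:M\to N$ be a pluri-harmonic map which is a submersion at one point. Then $f$ is onto. After replacing $N$, if necessary, by a double cover to which $f$ lifts, there is a complex structure $J$ on $N$ such that:
\begin{enumerate}
\item $f$ is holomorphic, and $\pm J$ depends only on $g$;
\item $g=h+q+\bar q$, where $h$ is a K\"ahler metric and $q$ is a holomorphic symmetric $2$-tensor;
\item in the negative case, $h$ has negative holomorphic bisectional curvature;
\item in the positive case, $q=0$ and $N$ is biholomorphic to $\C\P^n$.
\end{enumerate}
\end{theorem}

\noindent In the negative case $q$ can be nonzero, even under \eqref{HN} (Example \ref{ex}). Thus $J$ need not be orthogonal or parallel, and it cannot be found from the holonomy of $g$. Applying Theorem \ref{A} to Hermitian harmonic maps, we obtain

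\begin{theorem}\label{B}
Let $(N,g)$ be a compact Riemannian manifold of dimension at least three with negative sectional curvature and Hermitian-negative curvature. Let $M$ be a compact astheno-K\"ahler manifold and $\phi:M\to N$ a continuous map.
\begin{enumerate}
\item Suppose every map homotopic to $\phi$ is onto, as happens if $\phi$ has nonzero degree. Then, up to a double cover, $N$ is a projective manifold with ample cotangent bundle and $\phi$ is homotopic to a holomorphic map.
\item Suppose $\phi$ is a homotopy equivalence. Then it is homotopic to a Hermitian harmonic map, and every such map is a diffeomorphism.
\item Any two compact astheno-K\"ahler manifolds homotopy equivalent to $N$ are biholomorphic or conjugate biholomorphic.
\end{enumerate}
\end{theorem}

\noindent Part (2) is an analogue in higher dimensions of the theorem of Schoen-Yau \cite{ScY} and Sampson \cite{Sa1} on harmonic diffeomorphisms of surfaces. For general negatively curved manifolds that statement is false \cite{FJ2}. Part (1) may be compared with the theorem of Chen and Yang \cite{CY} that a compact K\"ahler manifold homotopy equivalent to a negatively curved manifold has ample canonical bundle.

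In Sections \ref{cont} and \ref{rigid}, we show that strong rigidity only requires information on one small open set. The condition there is \emph{weak non-degeneracy} (Definition \ref{wnd}): the curvature tensor is not a direct sum, and it does not vanish on a subspace of half the dimension.

\begin{theorem}\label{C}
Let $(N,g)$ be a compact Riemannian manifold of dimension at least three with Hermitian-negative curvature. Suppose the curvature is weakly non-degenerate on a nonempty open set; for instance, suppose the sectional curvature is negative at one point. Then any two compact K\"ahler manifolds homotopy equivalent to $N$ are biholomorphic or conjugate biholomorphic.
\end{theorem}

\noindent Theorem \ref{C} contains Theorem \ref{siu}. It also contains Siu's theorem for irreducible symmetric domains, and the proof does not use their classification. Since $g$ is only smooth, $N$ may be flat on large open sets, where it carries no preferred complex structure. The key ingredient is a unique continuation theorem for pluri-harmonic maps \emph{up to reparametrization} (Proposition \ref{ucp}). Combined with a plurisubharmonic counting function, it extends a local biholomorphism across these sets.

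As an application, we obtain

\begin{corollary}\label{exotic}
Let $N$ be a smooth manifold which is homeomorphic, but not diffeomorphic, to a compact ball quotient of complex dimension at least two. Then no metric of negative sectional curvature on $N$ is Hermitian-negative. In particular, none has nonpositive curvature operator.
\end{corollary}

\noindent Farrell and Jones \cite{FJ} constructed such manifolds with curvature arbitrarily close to $1/4$-pinched.

We do not settle Yau's conjecture under negative sectional curvature alone, and we do not remove the astheno-K\"ahler condition. In Theorem \ref{B}, these two extra hypotheses, \eqref{HN} and the astheno-K\"ahler condition, serve only to make the map pluri-harmonic.

\section{Pluri-harmonic map equations}

\subsection{The induced K\"ahler metric}
We write $R(X,Y,Z,W)=g(R(X,Y)Z,W)$ and $K(X,Y)=R(X,Y,Y,X)$. The tensors $g$ and $R$ are extended complex linearly, and $\langle Z,W\rangle=g(Z,\bar W)$.

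Let $M$ be a complex manifold, $f:M\to(N,g)$ a smooth map, and $E=f^*TN\otimes\C$ with the induced connection $\nabla$. Let $\p f:T^{1,0}M\to E$ be the restriction of $f_*$, and let $V_x\subset E_x$ be its image at $x$. The map $f$ is \emph{pluri-harmonic} if $\nabla_{\bar Y}(f_*X)=0$ for all local holomorphic vector fields $X,Y$. Differentiating this equation once more and conjugating gives
\begin{equation}\label{VV}
R(X,Y)\bar Z=0\qquad\text{for } X,Y,Z\in V,
\end{equation}
where $V=V_x$.

For complex vectors $X,Y$, the mean value of $K(e^{is}X+e^{-is}\bar X,\ e^{it}Y+e^{-it}\bar Y)$ over $s,t\in[0,2\pi]$ is
\begin{equation}\label{mean}
2R(X,Y,\bar Y,\bar X)+2R(X,\bar Y,Y,\bar X).
\end{equation}
If $X,Y\in V$, then by \eqref{VV} and the Bianchi identity this equals $2R(Y,\bar Y,X,\bar X)$.

Put $h(X,\bar Y)=\langle f_*X,f_*Y\rangle$, and let $M^\circ$ be the open set where $\p f$ is injective. On $M^\circ$ we identify $T^{1,0}M$ with $V$ and write
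\begin{equation}\label{split}
\nabla X=DX+\sigma(\cdot,X),\qquad DX\in V,\quad \sigma(\cdot,X)\in V^\perp .
\end{equation}
Here $V^\perp$ is the orthogonal complement for $\langle\ ,\ \rangle$. The next lemma is standard (cf. \cite{Sa2}).

\begin{lemma}\label{gauss}
Let $f$ be pluri-harmonic. The $(2,0)$-part $q$ of $f^*g$ is holomorphic. On $M^\circ$, the metric $h$ is K\"ahler with Levi-Civita connection $D$, the form $\sigma(\cdot,X)$ has type $(1,0)$, and
\begin{equation}\label{G}
R^h(Y,\bar Y,X,\bar X)=R(Y,\bar Y,X,\bar X)-|\sigma(Y,X)|^2 .
\end{equation}
In particular, $h$ has nonpositive bisectional curvature if $K\le 0$.
\end{lemma}

\begin{proof}
For holomorphic $X,Y,Z$ we have $\bar Z\,g(f_*X,f_*Y)=0$, so $q$ is holomorphic. The pluri-harmonic equation says that $D^{0,1}=\bp$ and that $\sigma$ has type $(1,0)$. Hence $D$ is the Chern connection of $h$. It is torsion free, because $\nabla_X(f_*Y)=\nabla_Y(f_*X)$ for coordinate fields. Formula \eqref{G} is the Gauss equation of $V\subset E$. The last assertion follows from \eqref{mean}.
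\end{proof}

The operator $\nabla^{0,1}$ need not be integrable. The following is enough for us.

\begin{lemma}\label{zero}
Let $s\not\equiv0$ be a section of a complex vector bundle with connection over $M$, with $\nabla^{0,1}s=0$. Then $\{s\neq0\}$ is dense and meets every coordinate ball in a connected set. This applies to $s=\Lambda^k\p f$ when $f$ is pluri-harmonic.
\end{lemma}

\begin{proof}
Over a complex curve, $\nabla^{0,1}$ defines a holomorphic structure. Suppose $s(x)\neq0$ at a point of a coordinate ball. Then $s$ has isolated zeros on every complex line through $x$ in the ball. So $\{s\neq 0\}$ is dense and connected in that ball. Since $M$ is connected, every coordinate ball contains such a point.
\end{proof}

\subsection{Hermitian harmonic maps}
A map from a Hermitian manifold $(M,\omega)$ is \emph{Hermitian harmonic} if the $\omega$-trace of $\nabla^{0,1}\p f$ vanishes. When $\omega$ is K\"ahler, this is the harmonic map equation. We use the following known results.

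\begin{lemma}\label{known}
Let $(M,\omega)$ be a compact Hermitian manifold with $\dim_\C M\ge2$, let $(N,g)$ be compact, and let $\phi:M\to N$ be continuous.
\begin{enumerate}
\item \cite{ES} If $\omega$ is K\"ahler and $K\le0$, then $\phi$ is homotopic to a harmonic map.
\item \cite{JY} If $K<0$ and $\phi$ is not homotopic to a map into a closed geodesic, then $\phi$ is homotopic to a Hermitian harmonic map.
\item \cite{Sa2}, \cite{JY}, \cite[Section 6.2]{LY} If $\omega$ is astheno-K\"ahler and \eqref{HN} holds, then every Hermitian harmonic map $M\to N$ is pluri-harmonic.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{hhe}
A holomorphic homotopy equivalence $\phi:M\to M'$ between compact complex manifolds is biholomorphic.
\end{lemma}

\begin{proof}
The map has degree one, so it is a modification. Let $n=\dim_\C M$ and let $\Sigma$ be the zero divisor of its Jacobian. Then $Z=\phi(\Sigma)$ has codimension at least two, and $M\setminus\Sigma\cong M'\setminus Z$. In Borel-Moore homology,
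\[
H_{2n-1}(M\setminus\Sigma)=H_{2n-1}(M'\setminus Z)=H_{2n-1}(M').
\]
So $H_{2n-1}(M)\to H_{2n-1}(M\setminus\Sigma)$ is onto, and therefore $H_{2n-2}(\Sigma)\to H_{2n-2}(M)$ is injective. Since $\phi_*[\Sigma]=0$, the divisor $\Sigma$ is empty.
\end{proof}

\section{Manifolds with weakly non-degenerate curvatures}

In this section, $R$ is an algebraic curvature tensor on a real vector space $T$ of dimension at least three. No inner product is involved.

\subsection{Weak non-degeneracy}

\begin{definition}\label{wnd}
The tensor $R$ is \emph{weakly non-degenerate} if
\begin{enumerate}
\item there is no decomposition $T=T'\oplus T''$ into nonzero subspaces such that $R$ is the direct sum of its restrictions to $T'$ and $T''$;
\item $R$ does not vanish identically on any subspace of dimension at least $\frac12\dim T$.
\end{enumerate}
\end{definition}

If either condition fails, some plane has zero curvature. So tensors of negative or positive sectional curvature are weakly non-degenerate.

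\begin{lemma}\label{symm}
An irreducible symmetric space of noncompact type and dimension at least three has weakly non-degenerate curvature.
\end{lemma}

\begin{proof}
Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Suppose $R$ splits along $\mathfrak p=\mathfrak p'\oplus\mathfrak p''$. Then $[\mathfrak p',\mathfrak p'']=0$. The algebra $\mathfrak k'=[\mathfrak p',\mathfrak p']$ kills $\mathfrak p''$, and $\mathfrak k''=[\mathfrak p'',\mathfrak p'']$ kills $\mathfrak p'$. So $\mathfrak k'$ and $\mathfrak k''$ commute, and $\mathfrak k=\mathfrak k'+\mathfrak k''$. The subspace killed by $\mathfrak k'$ is then $\mathfrak k$-invariant and nonzero. Hence $\mathfrak k'=0$, and likewise $\mathfrak k''=0$, which is absurd.

A subspace on which $R$ vanishes is abelian, so its dimension is at most the rank. The dimension of $\mathfrak p$ is the rank plus the sum of the multiplicities of the positive restricted roots. This exceeds twice the rank, except for the hyperbolic plane.
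\end{proof}

\begin{lemma}\label{real}
Suppose $R$ has negative or positive sectional curvature. If a complex subspace $V\subset T\otimes\C$ satisfies \eqref{VV} and $\dim_\C V\geq2$, then $V\cap\bar V=0$.
\end{lemma}

\begin{proof}
Otherwise $V\cap\bar V$ contains a real vector $X\neq0$. Choose $Z\in V$ such that $Y=Z+\bar Z$ is independent of $X$. By \eqref{VV}, $R(X,Z,X,\cdot)=0$. Adding the conjugate equation gives $K(X,Y)=0$.
\end{proof}

\subsection{Compatible complex structures}
For $S\in\operatorname{End}T$, let $a_i$ be the operator on $4$-tensors which applies $S$ to the $i$-th argument. These four operators commute. Put
\[
\cA=\{S\in\operatorname{End}T:\ (a_1+a_2-a_3-a_4)R=0\}.
\]
This is a vector space containing the identity. Comparing types shows that a complex structure $J$ lies in $\cA$ exactly when $V=T^{1,0}_J$ satisfies \eqref{VV}.

The first assertion below is known for symmetric endomorphisms \cite{MM}.

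\begin{lemma}\label{jordan}
If $S\in\cA$, then $S^2\in\cA$. Hence $\cA$ is closed under $(S,S')\mapsto SS'+S'S$. If $S\in\cA$ and $S^2=0$, then $R$ vanishes on the image of $S$.
\end{lemma}

\begin{proof}
Put $L=a_1+a_2-a_3-a_4$. The tensors $R(Y,Z,X,W)$ and $R(Z,X,Y,W)$ are killed, respectively, by
\[
L+2(a_3-a_1)\qquad\text{and}\qquad -L+2(a_1-a_4).
\]
By the Bianchi identity, the product of these two operators kills $R$. Since $LR=0$, we get
\begin{equation}\label{prod}
(a_1-a_3)(a_1-a_4)R=0 .
\end{equation}
Modulo $L$ we have $a_1^2+a_2^2-a_3^2-a_4^2\equiv2(a_1-a_3)(a_1-a_4)$. So $S^2\in\cA$. If $S^2=0$, applying $a_1a_2$ to \eqref{prod} gives $a_1a_2a_3a_4R=0$.
\end{proof}

\begin{proposition}\label{unique}
Let $R$ be weakly non-degenerate, with $K\le0$ or $K\ge0$. If $\cA$ contains a complex structure $J$, then $\cA=\R\oplus\R J$. In particular, $\pm J$ are the only complex structures in $\cA$.
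\end{proposition}

\begin{proof}
Replacing $R$ by $-R$ if necessary, we assume $K\le0$. By first variation,
\begin{equation}\label{fv}
K(X,Y)=0\quad\Longrightarrow\quad R(X,Y,Y,\cdot)=0 .
\end{equation}

\emph{Step 1. We have $H(X):=K(X,JX)<0$ for all $X\neq0$.}
Let $R^0$ be the average of $R$ under the circle $e^{tJ}$. It is a K\"ahler curvature tensor with $K^0\le0$, and it has the same function $H$. As in \cite{Zh}, the K\"ahler identities give
\[
0\geq K^0(X+tY,JX-tJY)=H(X)-2t^2\big(K^0(X,Y)+K^0(X,JY)\big)+t^4H(Y).
\]
Suppose $H(X)=0$. Then $K^0(X,Y)=0$ for all $Y$, and so $K(X,Y)=0$ for all $Y$. By \eqref{fv}, the tensor $R(X,\cdot,\cdot,\cdot)$ is totally skew. It therefore vanishes by the Bianchi identity. Thus $\R X$ is a direct summand, contrary to Definition \ref{wnd}(1).

In particular, by Lemma \ref{jordan}, $\cA$ contains no $S\ne0$ with $S^2=0$ and $J$-invariant image.

\emph{Step 2. Every $J$-linear $c\in\cA$ is a complex scalar.}
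By Lemma \ref{jordan}, $\cA$ contains the algebra $\C[c]$, where $\sq$ acts as $J$. By Step 1 this algebra has no nonzero nilpotent elements. If $c$ is not a scalar, $\C[c]$ therefore contains an idempotent $P\neq0,1$. Put $T'=\operatorname{im}P$ and $T''=\ker P$.

Both $J$ and $J(2P-1)$ lie in $\cA$. Let $X$ and $Y$ be $(1,0)$-vectors for $J$ in $T'\otimes\C$ and $T''\otimes\C$. The first term of \eqref{mean} vanishes because $J\in\cA$. The second vanishes because $J(2P-1)\in\cA$. Since $K\le0$, it follows that $K(X,Y)=0$ for all real $X\in T'$ and $Y\in T''$.

Now let $X,X'\in T'$ and $Y,Y',Y''\in T''$. By \eqref{fv}, $R(X,Y,Y',\cdot)$ is skew in $Y,Y'$. So $R(X,Y,Y',Y'')$ is totally skew in its last three arguments, and it vanishes. The same holds with $T'$ and $T''$ exchanged. Since $P\in\cA$, we have $R(X,X',Y,Y')=0$. By the Bianchi identity, $R(X,Y,Y',X')$ is then symmetric in $Y,Y'$, so it vanishes too. Thus $R$ is a direct sum, a contradiction.

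\emph{Step 3. Every $J$-antilinear $b\in\cA$ is zero.}
Suppose $b\neq0$. By Step 2, $b^2=\kappa$ is a complex scalar. It commutes with $b$, so it is real. The case $\kappa=0$ is excluded by Step 1.

If $\kappa>0$, then $S=b+\sqrt\kappa J\in\cA$ satisfies $S^2=0$ and $SJ+JS=-2\sqrt\kappa$. So $S$ has rank at least $\frac12\dim T$, and $R$ vanishes on its image. This contradicts Definition \ref{wnd}(2).

If $\kappa<0$, put $I_1=J$, $I_2=b/\sqrt{-\kappa}$ and $I_3=I_1I_2$. Fix $X\neq0$, and restrict $R$ to the $4$-space with oriented orthonormal basis $X,I_1X,I_2X,I_3X$. Let $\omega_1,\omega_2,\omega_3$ be the self-dual bivectors of $I_1,I_2,I_3$. Let $\eta_1,\eta_2,\eta_3$ be the corresponding anti-self-dual ones, so that $\omega_1+\eta_1=2X\wedge JX$. Let $Q$ be the quadratic form on bivectors defined by $R$, with $Q(Y\wedge Z)=K(Y,Z)$.

For $I_1$, the bivectors of types $(2,0)$ and $(0,2)$ are spanned by $\omega_2\pm\sq\,\omega_3$. So $I_1\in\cA$ gives $Q(\omega_2)+Q(\omega_3)=0$. Likewise $I_2\in\cA$ gives $Q(\omega_1)+Q(\omega_3)=0$. Put $a=Q(\omega_1)=Q(\omega_2)=-Q(\omega_3)$. The Bianchi identity gives $\sum Q(\eta_j)=\sum Q(\omega_i)=a$. Each $\omega_i\pm\eta_j$ is decomposable, and hence
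\[
0\ \ge\ \sum_{j,\pm}Q(\omega_i\pm\eta_j)=6Q(\omega_i)+2a .
\]
Taking $i=1$ and $i=3$ gives $a=0$. Then all terms of the sum vanish, and $H(X)=0$. This contradicts Step 1.

Finally, write $S\in\cA$ as $c+b$, with $c$ linear and $b$ antilinear. By Lemma \ref{jordan}, $2Jc=JS+SJ$ lies in $\cA$. Hence so do $c$ and $b$, and Steps 2 and 3 apply.
\end{proof}

\begin{remark}
Suppose a pluri-harmonic map to an irreducible locally symmetric space of noncompact type and dimension at least three is a local diffeomorphism at one point. By Proposition \ref{unique}, the complex structure it induces there is invariant under the connected isotropy group. So the symmetric space is Hermitian. This recovers the equidimensional case of the theorem of Carlson and Toledo \cite{CT}.
\end{remark}

\section{The complex analyticity of pluri-harmonic maps}\label{analytic}

\subsection{The complex structure of the target}

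\begin{proof}[Proof of Theorem \ref{A}]
At a point where $f$ is a submersion, $V+\bar V=E$ and $\dim V\geq2$. By Lemma \ref{real}, the sum is direct. So $\dim N=2n$ with $n\ge2$. The same lemma shows that $\dim V_x\le n$ for every $x$. It also shows that $f$ is a submersion exactly on
\[
M'=\{x:\dim V_x=n\}=\{\Lambda^n\p f\neq0\}.
\]

Off $M'$ the real rank of $f$ is at most $2n-2$. By the Sard-Federer theorem \cite[3.4.3]{Fe}, the compact set $\Sigma=f(M\setminus M')$ has Hausdorff dimension at most $2n-2$. So $N\setminus\Sigma$ is connected and dense. The set $f(M)\setminus\Sigma$ is nonempty, open and closed in it. Hence $f$ is onto.

Let $p\in N$. Choose $x_k\in M'$ with $f(x_k)\to p$, such that $V_{x_k}$ converges to a subspace $V$. Then $V$ has dimension $n$ and satisfies \eqref{VV}. By Lemma \ref{real}, it is the $(1,0)$-space of a complex structure $J_p\in\cA_p$. By Proposition \ref{unique}, $\cA_p=\R\oplus\R J_p$.

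The spaces $\cA_p$ are thus the kernels of a smooth bundle map of constant rank. So they form a smooth bundle, and
\[
\widehat N=\{(p,J):J\in\cA_p,\ J^2=-1\}
\]
is a smooth double cover of $N$. It has a tautological almost complex structure.

On $M'$ the subspaces $V_x$ define a lift of $f$ to $\widehat N$. By Lemma \ref{zero}, $M'$ is dense and meets every coordinate ball in a connected set. So the lift extends to $M$. Replace $N$ by the component of $\widehat N$ containing the image. Then $f_*$ is complex linear on $M'$, and hence on $M$.

Over a regular value, $f$ is a submersion with complex linear differential, so the Nijenhuis tensor of $J$ vanishes there. By density, $J$ is integrable. This proves (1).

Near a regular value, $f$ has a holomorphic section. So the identity map $(N,J)\to(N,g)$ is pluri-harmonic there, and by density it is pluri-harmonic everywhere. Lemma \ref{gauss} now gives (2). Formulas \eqref{mean} and \eqref{G} give (3).

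Suppose finally that $K>0$ and $q\neq0$. Let $|q(X,X)|/h(X,\bar X)$ attain its maximum at a nonzero vector $X\in V=T^{1,0}_pN$. Extend $X$ to a local holomorphic vector field with $DX=0$ at $p$. The function
\[
F=\log|q(X,X)|-\log h(X,\bar X)
\]
has a local maximum at $p$. From $dF(p)=0$ we obtain
\[
0=Y\big(q(X,X)\big)=2g(\sigma(Y,X),X)=2\langle\sigma(Y,X),\bar X\rangle\qquad (Y\in V).
\]
Since $\bar X\notin V$, this places $\sigma(Y,X)$ in a hyperplane of the $n$-dimensional space $V^\perp$. Hence $\sigma(Y,X)=0$ for some $Y\neq0$. The function $\log|q(X,X)|$ is pluri-harmonic. So \eqref{G} and \eqref{mean} give
\[
\p\bp F(Y,\bar Y)=\frac{R^h(Y,\bar Y,X,\bar X)}{|X|^2}=\frac{R(Y,\bar Y,X,\bar X)}{|X|^2}>0 ,
\]
which is impossible at a maximum. Thus $g=h$ is a K\"ahler metric of positive sectional curvature. By \cite{Mo,SiY}, $N$ is biholomorphic to $\C\P^n$.
\end{proof}

\subsection{Hermitian harmonic maps to negatively curved manifolds}

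\begin{proof}[Proof of Theorem \ref{B}]
(1) By Lemma \ref{known}, $\phi$ is homotopic to a Hermitian harmonic map $f$, and $f$ is pluri-harmonic. It is onto, so by Sard's theorem it is a submersion somewhere. Theorem \ref{A} applies. Negative bisectional curvature makes the cotangent bundle ample, and in particular $N$ is projective.

(2) Here $f$ is onto on fundamental groups, so no double cover is needed. The map $f:M\to(N,J)$ is a holomorphic homotopy equivalence. By Lemma \ref{hhe}, it is biholomorphic.

(3) By the proof of (2), each of the two manifolds is biholomorphic to $(N,J)$ or to $(N,-J)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
If such a metric existed, Theorem \ref{B}(2) would give a diffeomorphism from the ball quotient to $N$. A nonpositive curvature operator implies \eqref{HN}.
\end{proof}

\section{Continuation of pluri-harmonic maps}\label{cont}

Let $f_i:M_i\to(N,g)$, $i=1,2$, be pluri-harmonic maps from complex manifolds of the same dimension $n$. Let $h_i$ be the induced K\"ahler metric on $M_i^\circ$.

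\begin{definition}
A point $y\in M_2^\circ$ is a \emph{partner} of $x\in M_1^\circ$ if there is a germ of biholomorphism $\phi$ with $\phi(x)=y$ and $f_2\circ\phi=f_1$.
\end{definition}

Such a germ is an isometry from $h_1$ to $h_2$. For real analytic K\"ahler metrics, holomorphic isometries can be continued by Calabi's method \cite{Ca}. Our metrics are only smooth.

\subsection{Local continuation}
We couple a $\bp$-equation with ordinary differential equations and apply Carleman estimates. This device was used for other geometric equations by Biquard \cite{Bi} and Kotschwar \cite{Ko}. No curvature condition is needed.

\begin{proposition}\label{ucp}
The set of pairs $(x,y)$ such that $y$ is a partner of $x$ is closed in $M_1^\circ\times M_2^\circ$.
\end{proposition}

\begin{proof}
Let $(x_k,y_k)$ be such pairs, with germs $\phi_k$, converging to $(x,y)\in M_1^\circ\times M_2^\circ$. Choose $r_1>0$ such that, for large $k$, the closed balls of radius $r_1$ about $x_k$ and $y_k$ are normal balls, and are mapped into one coordinate chart of $N$. Near $x_k$, the isometry $\phi_k$ equals
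\[
\Phi_k=\exp_{y_k}\circ\, d\phi_k\circ\exp_{x_k}^{-1}.
\]
We claim that $\Phi_k$ is holomorphic and $f_2\circ\Phi_k=f_1$ on the whole open ball. A subsequence of $\Phi_k$ then converges to a holomorphic isometry, which shows that $y$ is a partner of $x$.

Fix $k$ and a unitary frame at $x_k$, and carry it to $y_k$ by $d\phi_k$. Use the two exponential maps to identify both balls with $\{z\in\C^n: r=|z|\le r_1\}$. For each of the two maps, extend the frame by radial parallel transport to a unitary frame $e_\alpha$. Let $\theta=(\theta^\alpha)$ be its coframe and $\gamma=(\gamma_\alpha^\beta)$ its connection form. Put $P_\alpha=f_*e_\alpha$ and $\sigma_{\beta\alpha}=\sigma(e_\beta,e_\alpha)$. Then
\begin{equation}\label{str}
df=P_\alpha\theta^\alpha+\bar{P_\alpha\theta^\alpha},\qquad
\nabla P_\alpha=\gamma_\alpha^\beta P_\beta+\sigma_{\beta\alpha}\theta^\beta,\qquad
d\theta=-\gamma\wedge\theta .
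\end{equation}
Let $u$ be the list of components of $f,P,\theta,\gamma$, taken in the coordinates $z$ and in the chart of $N$.

By the Gauss equation, the curvature form $\Omega=d\gamma+\gamma\wedge\gamma$ is a smooth function of $(u,\sigma)$. This function depends only on $g$. The Euler field $\mathcal E=r\p_r$ satisfies $\theta(\mathcal E)=z$ and $\gamma(\mathcal E)=0$. Hence
\[
L_{\mathcal E}\theta=dz+\gamma z,\qquad L_{\mathcal E}\gamma=\iota_{\mathcal E}\Omega .
\]
Together with the first two equations of \eqref{str}, this gives
\begin{equation}\label{ode}
\p_ru=F(z,u,\sigma)\qquad (z\neq0).
\end{equation}
Next take the covariant exterior derivative of the second equation of \eqref{str}, and evaluate it on $(\bar e_\mu,e_\beta)$. The only derivative of $\sigma$ which appears is $\nabla_{\bar e_\mu}\sigma_{\beta\alpha}$. The other terms are expressed by \eqref{str}, by $\Omega$ and by $R$. So
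\begin{equation}\label{pde}
\bar e_\mu(\sigma)=F_\mu(u,\sigma).
\end{equation}
The smooth functions $F$ and $F_\mu$ are the same for both maps.

Let $\xi=\sigma^{(1)}-\sigma^{(2)}$ and $\eta=u^{(1)}-u^{(2)}$. Both vanish on some ball $r\le r_0$. The frame $e_\alpha$ is a smooth function of $\theta$. Subtracting the equations therefore gives
\begin{equation}\label{ineq}
|\bp\xi|+|\p_r\eta|\le C(|\xi|+|\eta|),
\end{equation}
where $\bp$, norms and volumes refer to the first K\"ahler structure.

Take $\rho=e^{-ar}$, with $a$ so large that $\rho$ is strictly subharmonic on $r_0/2\le r\le r_1$. Let $w$ be a smooth function with compact support in the interior of this annulus, and let $\tau>0$. Integration by parts on a K\"ahler manifold gives
\[
\int|\bp w|^2e^{\tau\rho}=\int|\p w+\tau w\,\p\rho|^2e^{\tau\rho}+\tau\int h_1^{\alpha\bar\beta}\rho_{\alpha\bar\beta}\,|w|^2e^{\tau\rho}.
\]
The divergence theorem gives
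\[
\tau\int|\rho'|\,|w|^2e^{\tau\rho}=\int\operatorname{div}(|w|^2\p_r)\,e^{\tau\rho}\le\int\big(|\p_rw|^2+C|w|^2\big)e^{\tau\rho}.
\]
So there is $c>0$ such that, for large $\tau$, both $\int|\bp w|^2e^{\tau\rho}$ and $\int|\p_rw|^2e^{\tau\rho}$ are at least $c\tau\int|w|^2e^{\tau\rho}$.

Let $r_0<r_2<r_1$. Let $\chi$ be a cutoff function equal to $1$ on $r\le r_2$ and to $0$ near $r=r_1$. Apply the two estimates to the components of $\chi\xi$ and $\chi\eta$. Using \eqref{ineq}, we obtain
\[
(c\tau-C)\int\chi^2(|\xi|^2+|\eta|^2)e^{\tau\rho}\le Ce^{\tau\rho(r_2)},
\]
with $C$ independent of $\tau$. Letting $\tau\to\infty$ gives $\xi=\eta=0$ on $r<r_2$. Since $r_2$ is arbitrary, the two maps and the two coframes agree on the whole ball. This proves the claim.
\end{proof}

\subsection{Global continuation}

\begin{theorem}\label{count}
Suppose that $M_1,M_2$ are compact K\"ahler manifolds, that $M_1^\circ$ and $M_2^\circ$ are nonempty, and that $N$ has nonpositive sectional curvature.
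\begin{enumerate}
\item If some point of $M_1^\circ$ has at least $k$ partners, then almost every point of $M_1^\circ$ has at least $k$ partners.
\item If every point of some nonempty open subset of $M_1^\circ$ has exactly one partner, then there is a meromorphic map $\phi:M_1\dashrightarrow M_2$ with $f_2\circ\phi=f_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\omega_i$ be a K\"ahler form on $M_i$, and let $\alpha_i$ be the $(1,1)$-form of $h_i$. By Lemma \ref{zero}, $M_i^\circ$ is connected and dense. So $\alpha_i$ is a smooth closed semipositive form on $M_i$, with $\int\alpha_i^n>0$.

By Lemma \ref{gauss}, $h_i$ has nonpositive Ricci curvature. Hence
\[
\ell_i=\log(\alpha_i^n/\omega_i^n)
\]
is quasi-plurisubharmonic on $M_i$. It equals $-\infty$ exactly on $M_i\setminus M_i^\circ$.

By Demailly and P\u aun \cite{DP}, a nef class with positive top self-intersection on a compact K\"ahler manifold contains a K\"ahler current with analytic singularities. Apply this to $[\alpha_2]$, and add a small multiple of $\ell_2$ to the potential. We obtain a continuous function $\psi:M_2\to[-\infty,0]$, smooth where it is finite, such that
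\[
\alpha_2+\ddb\psi\geq\varepsilon\omega_2,\qquad \psi=-\infty\ \text{ on } M_2\setminus M_2^\circ .
\]
Choose also a continuous quasi-plurisubharmonic function $G:M_2\times M_2\to[-\infty,0]$ which is smooth off the diagonal and equals $-\infty$ on it.

(1) For small $\delta>0$ and $x\in M_1^\circ$, define
\[
v_k(x)=\sup\Big\{\sum_{a=1}^k\psi(y_a)+\delta\sum_{a<b}G(y_a,y_b):\ y_1,\dots,y_k\text{ are partners of }x\Big\}.
\]
The supremum of the empty set is $-\infty$. If $v_k(x)$ is finite, then $x$ has $k$ distinct partners.

A lower bound for the expression in braces confines the $y_a$ to a compact subset of $M_2^\circ$. So Proposition \ref{ucp} shows that $v_k$ is upper semicontinuous, and that the supremum is attained whenever it is finite.

Let it be attained at $x$ by partners with germs $\phi_1,\dots,\phi_k$. Near $x$, the smooth function
\[
w=\sum_a\psi\circ\phi_a+\delta\sum_{a<b}G(\phi_a,\phi_b)
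\]
satisfies $w\le v_k$ and $w(x)=v_k(x)$. Since $\phi_a^*\alpha_2=\alpha_1$, we have
\[
k\alpha_1+\ddb w\geq(\varepsilon-Ck\delta)\sum_a\phi_a^*\omega_2\geq0
\]
once $\delta$ is small, with $C$ depending only on $G$. Thus the sum of $v_k$ and a local potential of $k\alpha_1$ satisfies the sub-mean value inequality on small discs. So either $v_k\equiv-\infty$ on $M_1^\circ$, or $v_k$ is $k\alpha_1$-plurisubharmonic and finite almost everywhere.

If some point has $k$ distinct partners, then the corresponding function $w$ is finite at almost all nearby points. So $v_k\not\equiv-\infty$, and (1) follows.

(2) By (1), no point has two partners. So the partner relation is the graph of a holomorphic map $\phi$ on an open subset of $M_1^\circ$. The function $v=v_1$ equals $\psi\circ\phi$ on this set and $-\infty$ elsewhere. It is bounded above. Hence it extends across the closed pluripolar set $M_1\setminus M_1^\circ$ to an $\alpha_1$-plurisubharmonic function on $M_1$.

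The set $A=\{v+\ell_1=-\infty\}$ is closed and locally complete pluripolar. On $M_1\setminus A$, the map $\phi$ is defined, $v$ is smooth, and
\[
\omega_1+\varepsilon\phi^*\omega_2\le C\omega_1+\ddb v .
\]
The bounded functions $\max(v,-j)$ have total Monge-Amp\`ere mass $\int(C\omega_1)^n$. Letting $j\to\infty$ shows that
\[
\int_{M_1\setminus A}(\omega_1+\varepsilon\phi^*\omega_2)^n\le\int_{M_1}(C\omega_1)^n .
\]
So the graph of $\phi$ is an analytic subset of $(M_1\setminus A)\times M_2$ of finite volume.

We now use Bishop's theorem \cite[\S18.3]{Ch}: a pure-dimensional analytic set of finite volume in the complement of a closed, locally complete pluripolar set has analytic closure. The closure of our graph has exactly one point over each point of $M_1\setminus A$. It is therefore the graph of a meromorphic map. The identity $f_2\circ\phi=f_1$ holds on it by continuity.
\end{proof}

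\section{Strong rigidity}\label{rigid}

\begin{proof}[Proof of Theorem \ref{C}]
Let $M_1,M_2$ be compact K\"ahler manifolds homotopy equivalent to $N$. Then $\dim N=2n\geq4$, and \eqref{HN} gives $K\le0$. By Lemma \ref{known}, there are pluri-harmonic homotopy equivalences $f_i:M_i\to N$.

Choose a ball $U\subset N$ which consists of regular values of both maps, and on which the curvature is weakly non-degenerate. Each $f_i^{-1}(U)$ is a finite nonempty union of sheets, each mapped diffeomorphically onto $U$. Each sheet induces a complex structure on $U$ with values in $\cA$. By Proposition \ref{unique}, these structures are all equal to $J$ or to $-J$, for a single $J$ on $U$.

We first show that each $f_i$ has only one sheet over $U$. Suppose $d_+$ sheets of $f_i$ induce $J$ and $d_-$ sheets induce $-J$. Apply Theorem \ref{count}(1) to the pair of maps $(f_i,f_i)$. A point in a sheet of the first kind has exactly $d_+$ partners. A point in a sheet of the second kind has exactly $d_-$ partners. If both kinds occur, the theorem gives $d_+=d_-$. Then the degree of $f_i$ is even, which is impossible. So all sheets induce the same complex structure, and hence the same orientation. Their number is $|\deg f_i|=1$.

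Replace $M_2$ by its conjugate, if necessary, so that $f_1$ and $f_2$ induce the same complex structure on $U$. Every point of $f_1^{-1}(U)$ then has exactly one partner for the pair $(f_1,f_2)$. By Theorem \ref{count}(2), there is a meromorphic map $\phi:M_1\dashrightarrow M_2$ with $f_2\circ\phi=f_1$.

The manifold $M_2$ is K\"ahler and aspherical, so it contains no rational curve. By Hironaka's elimination of indeterminacy, a meromorphic map from a manifold to $M_2$ is therefore holomorphic. Since $f_2\circ\phi=f_1$, the map $\phi$ is a homotopy equivalence. By Lemma \ref{hhe}, it is biholomorphic.
\end{proof}

\begin{remark}
The homotopy classes of $f_1$ and $f_2$ were arbitrary. So the proof shows that every homotopy equivalence $M_1\to M_2$ is homotopic to a biholomorphism or a conjugate biholomorphism. By Lemma \ref{symm}, the theorem applies to compact quotients of irreducible bounded symmetric domains of dimension at least two.
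\end{remark}

We end with metrics which satisfy the hypotheses of Theorems \ref{B} and \ref{C} but are not K\"ahler.

\begin{example}\label{ex}
Let $(N,J,h)$ be a compact ball quotient of complex dimension at least two with a holomorphic symmetric $2$-tensor $q\neq0$. For instance, $q$ may be the square of a holomorphic $1$-form, and quotients with such forms exist \cite{Ka}. Put
\[
g_t=h+t(q+\bar q)
\]
for small real $t$. The Koszul formula shows that the identity map $(N,J)\to(N,g_t)$ is pluri-harmonic. So the curvature $R_t$ of $g_t$ satisfies \eqref{VV} with $V=T^{1,0}N$.

On the Grassmannian of complex $2$-planes in $TN\otimes\C$, consider the function
\[
k_t=R_t(Z,W,\bar W,\bar Z),
\]
where $Z,W$ is an $h$-unitary basis of the plane. Let $d$ be the distance to the set of planes contained in $V$ or in $\bar V$. By \eqref{VV}, $k_t$ and its first derivatives vanish on this set. Hence $|k_t-k_0|\le C|t|\,d^2$.

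The curvature operator of $h$ is negative definite on $(1,1)$-bivectors and zero on the others. For $Z=a+\bar b$ and $W=a'+\bar b'$ with $a,a',b,b'\in V$, the $(1,1)$-part of $Z\wedge W$ is $a\wedge\bar b'-a'\wedge\bar b$. It vanishes only when $d=0$. When $a,a'$ are independent, it is an injective function of $(\bar b,\bar b')$, and likewise with the two types exchanged. Hence $k_0\le-c\,d^2$ for some $c>0$.

So for small $t$, the metric $g_t$ is Hermitian-negative and has negative sectional curvature. Any parallel complex structure for $g_t$ would lie in $\cA$, and so would equal $\pm J$ by Proposition \ref{unique}. For $t\neq0$ these are not orthogonal. Thus $g_t$ is not K\"ahler for any complex structure.
\end{example}

\end{document}
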